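\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Ex}[Th]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\dV}{\,\mathrm{d}v_g}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}

\title[The sharp H\"older threshold for the constraint equations]{The sharp H\"older threshold for the Einstein-scalar field constraint equations with nearly constant mean curvature}
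\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Einstein-scalar field Lichnerowicz equation, with negative critical coefficient, coupled to the momentum constraint on a closed manifold without conformal Killing fields. The vacuum case is included. If the mean curvature is close to a constant in $\cC^\alpha$ for some $\alpha>1/3$, we prove that a solution exists for every nonzero transverse-traceless tensor, with no condition on the gradient of the mean curvature. For a given tensor, the solution is unique once the distance is small enough. Both statements are false for $\alpha=1/3$, on every such manifold and in every dimension $N\ge3$. Moreover, the smooth mean curvatures for which large multiples of a given tensor produce no solution are dense for the $\cC^{1/3}$ norm. The proofs rely on a cancellation of the quadratic interactions between oscillations of the mean curvature, and on a positivity property of the cubic ones.
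\end{abstract}
\maketitle

\section{Introduction}

Initial data for Einstein's equations, coupled to a scalar field with potential $U$, consist of a Riemannian manifold $(M,\widetilde g)$ of dimension $N\ge3$, a symmetric tensor $K$, and two functions $\psi$, $\widetilde\pi$. The Gauss and Codazzi equations force them to satisfy
\begin{align*}
\mathrm{Scal}_{\widetilde g}-|K|_{\widetilde g}^2+(\mathrm{Tr}_{\widetilde g}K)^2&=\widetilde\pi^2+|d\psi|_{\widetilde g}^2+2U(\psi),\\
\Div_{\widetilde g}K-d\,\mathrm{Tr}_{\widetilde g}K&=-\widetilde\pi\,d\psi.
\end{align*}
In the conformal method (see \cite{BI,CIP}), one prescribes a metric $g$, functions $\tau$, $\psi$, $\pi$, and a \emph{TT-tensor} $\sigma$, that is, a symmetric, trace-free, and divergence-free $2$-tensor. One then sets
\[
\widetilde g=u^{2^*-2}g,\qquad K=\frac\tau N\,\widetilde g+u^{-2}(\sigma+LW),\qquad\widetilde\pi=u^{-2^*}\pi,
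\]
where $2^*:=\frac{2N}{N-2}$ and $(LW)_{ij}:=\nabla_iW_j+\nabla_jW_i-\frac2N(\Div W)g_{ij}$. The constraints become a system for the function $u>0$ and the vector field $W$:
\begin{equation}\label{eq:main}
\left\{\begin{aligned}
-\Delta u+Vu&=\cB u^{2^*-1}+\frac{\cA}{u^{2^*+1}},\\
\Div LW&=\kappa^2u^{2^*}d\tau-\pi\,d\psi.
\end{aligned}\right.
\end{equation}
Here $\kappa:=\sqrt{(N-1)/N}$ and, with $c_N:=\frac{N-2}{4(N-1)}$,
\[
V=c_N(\mathrm{Scal}_g-|d\psi|^2),\qquad\cB=c_N(2U(\psi)-\kappa^2\tau^2),\qquad\cA=c_N(|\sigma+LW|^2+\pi^2).
\]
The \emph{vacuum} case is $U=0$, $\psi=\pi=0$.

For constant mean curvature $\tau$ (CMC), the system decouples and only the first equation, the \emph{Lichnerowicz equation}, is nonlinear. We refer to \cite{Isenberg,CIP,HPP,Premoselli} for closed manifolds, and to the work of Bieganowski, d'Avenia, and Schino \cite{BdAS}, which prompted the present one, for complete manifolds and rough coefficients. The basic question about the method is how far the CMC theory extends to the coupled system.

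The near-CMC theorems \cite{IM,ACI,HNT,Maxwell1} give existence, and in several cases uniqueness, when $d\tau/\tau$ is small in a Lebesgue norm. In vacuum, smallness in $L^N$ suffices for existence, by the limit equation criterion of Dahl, Gicquaud, and Humbert \cite{DGH}. For arbitrary $\tau$, vacuum solutions exist when the Yamabe invariant is positive and $\sigma\ne0$ is small \cite{HNT,Maxwell1,CG}. In the opposite direction, nonexistence or nonuniqueness was found for symmetric data on the flat torus \cite{Maxwell2} and on the round sphere \cite{CN}, which have conformal Killing fields. Without symmetry, Nguyen \cite{Nguyen1,Nguyen2} obtained both phenomena for large powers of a function $\tau>0$ that satisfies the non-generic inequality $|L(d\tau/\tau)|\le c|d\tau/\tau|^2$. His nonexistence theorem also requires $\sigma$ to vanish near the critical points of $\tau$. See \cite{DHKM} for a survey and numerical experiments, and \cite{Anderson} for a degree-theoretic approach.

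In this paper, we determine exactly in which H\"older norms closeness to a constant mean curvature guarantees existence and uniqueness. We fix $\psi\in\cC^\infty(M)$ and $U\in\cC^\infty(\R)$, and we use the following assumptions.
\begin{itemize}
\item[(G)] $(M,g)$ is smooth, closed, connected, of dimension $N\ge3$, and $LW=0$ only for $W=0$.
\item[(B)] $\tau\in\cC^\infty(M)$ and $\kappa^2\tau^2>2U(\psi)$ in $M$, that is, $\cB<0$.
\end{itemize}
Assumption (G) is the standard one, and it holds for generic metrics. In vacuum, (B) says that $\tau$ has no zeros.

\begin{Def}
By \emph{data} we mean a triple $(\tau,\sigma,\pi)$, where $\tau$ satisfies (B), $\sigma$ is a smooth TT-tensor, and $\pi\in\cC^\infty(M)$. A \emph{solution} is a smooth pair $(u,W)$ with $u>0$ that satisfies \eqref{eq:main}.
\end{Def}

We write $[\cdot]_\alpha$ for the H\"older seminorm and $\|\cdot\|_{\cC^\alpha}:=|\cdot|_{L^\infty}+[\cdot]_\alpha$.

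\begin{Th}\label{th:main}
Assume (G). Let $\tau_0$ be a constant satisfying (B), and let $1/3<\alpha<1$. There exist $\delta_0,C>0$ such that \eqref{eq:main} has a solution for all data with
\[
\|\tau-\tau_0\|_{\cC^\alpha}\le\delta_0\quad\text{and}\quad(\sigma,\pi)\ne(0,0),
\]
and every solution satisfies
\begin{equation}\label{eq:apriori}
|u|_{L^\infty}^{2^*}+|\sigma+LW|_{L^\infty}\le C(1+\|\sigma\|_{\cC^1}+\|\pi\|_{\cC^1}).
\end{equation}
Moreover, for every $(\sigma,\pi)\ne(0,0)$ there exists $\delta_1>0$ such that the solution is unique if $\|\tau-\tau_0\|_{\cC^\alpha}\le\delta_1$.
\end{Th}

Existence and uniqueness both break down at the endpoint.

\begin{Th}\label{th:non}
Assume (G). Let $\tau_0$ be any function satisfying (B), let $\Sigma$ be a finite-dimensional space of smooth TT-tensors, and let $\delta>0$. There exists $\tau$ satisfying (B), with
\[
\|\tau-\tau_0\|_{\cC^{1/3}}<\delta,
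\]
such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item For every $\pi$, the system \eqref{eq:main} has no solution if $\sigma\in\Sigma$ is sufficiently large.
\item If $\tau_0$ is constant, $\sigma\in\Sigma\setminus\{0\}$, and $\delta$ is below a positive threshold depending on $(\tau_0,\sigma,\pi)$, then \eqref{eq:main} has at least two solutions.
\end{enumerate}
The same is true for every smooth function sufficiently close to $\tau$ in $\cC^1$.
\end{Th}

In vacuum, the two results combine into a scale-invariant statement for a fixed TT-tensor.

\begin{Cor}\label{cor:vac}
Assume (G), let $\sigma\ne0$ be a smooth TT-tensor, and let $0<\alpha<1$. The following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item There exists $\delta>0$ such that the vacuum system \eqref{eq:main} has a solution for every smooth $\tau>0$ with $[\tau]_\alpha\le\delta\min\tau$.
\item $\alpha>1/3$.
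\end{enumerate}
\end{Cor}

\begin{Rem}Some comments are in order.
\begin{enumerate}[label=(\roman*)]
\item Theorem \ref{th:non} puts no condition on the topology, on the Yamabe invariant, or on the support of $\sigma$. It also shows that Theorem \ref{th:main} has no analogue for the uniform norm.
\item The hypothesis of Theorem \ref{th:main} neither implies nor follows from the smallness of $|d\tau|_{L^N}$.
\item We do not know whether $\delta_1$ can be chosen independently of $(\sigma,\pi)$. We also do not treat noncompact manifolds or the case $\cB_+\ne0$, which are the subject of \cite{BdAS} for the single equation.
\end{enumerate}
\end{Rem}

\begin{Ex}
In vacuum, let $\tau=1+\eps^\gamma\sin(\phi/\eps)$, with $\phi$ smooth and nonconstant and $1/3<\gamma<1$. For small $\eps$, the system is solvable for every $\sigma\ne0$, although $|d\tau/\tau|_{L^1}\to+\infty$ as $\eps\to0^+$.
\end{Ex}

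\begin{Ex}
A closed hyperbolic manifold satisfies (G), and its vacuum system is solvable for every $\sigma\neq0$ if $|d\tau/\tau|_{L^\infty}<\sqrt N$ \cite{DGH}. By Corollary \ref{cor:vac}, for each $\sigma\ne0$ there are smooth $\tau>0$, with $\max\tau/\min\tau$ arbitrarily close to $1$, for which there is no solution.
\end{Ex}

Let us explain where the exponent comes from. Put $A=\sigma+LW$. For large solutions, $u^{2^*}$ is nearly proportional to $|A|$, so the second equation resembles $\Div A=\kappa|A|\,df$, where $f=\log\tau$ in vacuum. An oscillation of $f$ with amplitude $\eta$ and wavelength $\eps$ produces on the right-hand side terms of size $\eta/\eps$, $\eta^2/\eps$, $\eta^3/\eps$, and so on. The first has zero average. So does the second, because the map from $f$ to the first variation of $A$ has a real symbol. The third has nonzero average, and it is of order one precisely when $\eta=\eps^{1/3}$. A similar count lies behind Onsager's exponent for the Euler equations \cite{Eyink,CET}.

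To prove Theorem \ref{th:main}, we express the quadratic cancellation as a commutator estimate and combine it with a local expansion of $u^{2^*}$, uniform in the size of the solution. The scheme is that of Gubinelli's controlled paths \cite{Gubinelli} and Hairer's reconstruction theorem \cite{Hairer}, with a model that depends on a parameter, as in Otto and Weber \cite{OW}. We prove the versions that we need. To prove Theorem \ref{th:non}, we superpose triples of resonant waves, a device familiar from \cite{Eyink} and from the averaging of oscillatory controls \cite{Liu}. Their cubic average is a force that $\Div A$ cannot balance. The passage to the limit equation, and the idea of excluding its solutions by testing against a vector field, come from \cite{DGH,Nguyen1}. The deduction of nonuniqueness from nonexistence also appears in \cite{Nguyen1}.

Section \ref{S:prel} contains the linear theory and some properties of the Lichnerowicz equation. In Section \ref{S:est}, we prove \eqref{eq:apriori}. In Section \ref{S:eps}, we construct the oscillating mean curvatures. In Section \ref{S:proof}, we prove Theorems \ref{th:main} and \ref{th:non} and Corollary \ref{cor:vac}.

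\section{Preliminaries}\label{S:prel}

From now on, (G) holds and $q\in(N,\infty)$ is fixed. We write $d(x,y)$ for the distance and $B(x,r)$ for closed geodesic balls. For a solution of \eqref{eq:main}, we set
\[
A:=\sigma+LW,\qquad\rho:=u^{2^*},\qquad b:=\sqrt{\kappa^2\tau^2-2U(\psi)},\qquad a:=\frac{\sqrt{|A|^2+\pi^2}}{b}.
\]
The first equation then reads
\begin{equation}\label{eq:lich}
\frac{\Delta u}{u}=V+c_Nb^2\rho^{2/N}\Bigl(1-\frac{a^2}{\rho^2}\Bigr).
\end{equation}

\subsection{Linear theory}

Let $\Psi^s$ denote the pseudodifferential operators on $M$ with symbols in $S^s_{1,0}$. We use the symbolic calculus and the following facts, whose constants are uniform on bounded subsets of $\Psi^s$.
\begin{itemize}
\item[(P1)] Operators in $\Psi^0$ are bounded on $L^2$, $L^q$, $W^{1,q}$, and $\cC^\alpha$, $0<\alpha<1$. For $s\in\{0,-1\}$, the $j$-th derivatives of the kernel of an operator in $\Psi^s$ are $O(d(x,y)^{-N-s-j})$ off the diagonal \cite{Taylor1,Taylor2}.
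\item[(P2)] If $P\in\Psi^1$, then $|[P,h]v|_{L^2}\le C\|h\|_{\cC^1}|v|_{L^2}$ for all smooth functions $h,v$. This is Calder\'on's commutator estimate, in the form due to Coifman and Meyer \cite{CM}; see also \cite[\S3.6]{Taylor2}.
\item[(P3)] The self-adjoint operators $G_\ell:=(1-\ell^2\Delta)^{-1}$, $0<\ell\le1$, form a bounded subset of $\Psi^0$ \cite[Chapter XII]{Taylor1}.
\end{itemize}

For symmetric trace-free $A$, there holds $\int_MA\cdot LW\dV=-2\int_M\Div A\cdot W\dV$. By (G), the elliptic operator $\Div L$ is invertible. We define
\[
\cT:=L(\Div L)^{-1}\in\Psi^{-1},\qquad\Pi:=\cT\Div\in\Psi^0.
\]
Thus $\cT\colon L^q\to W^{1,q}$ is bounded, $\Pi L=L$, and $1-\Pi$ is the $L^2$-orthogonal projection onto the TT-tensors. The second equation in \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:A}
A=\sigma+\cT(\kappa^2\rho\,d\tau-\pi\,d\psi).
\end{equation}
For covectors $k\ne0$ and $l$, with $l^\perp$ the component of $l$ orthogonal to $k$, put
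\begin{equation}\label{eq:ES}
E(k):=\frac1\kappa\Bigl(\frac{k\otimes k}{|k|^2}-\frac gN\Bigr),\qquad
S(k,l):=\frac{k\otimes l^\perp+l^\perp\otimes k}{|k|^2}+\frac{k\cdot l}{\kappa|k|^2}E(k).
\end{equation}
Both tensors have the form $k\otimes Y+Y\otimes k-\frac2N(k\cdot Y)g$, and
\[
|E(k)|=1,\qquad E(k)k=\kappa k,\qquad S(k,l)k=l,\qquad S(k,k)=E(k)/\kappa.
\]
Hence the principal symbol of $\cT$ is $-iS(k,\cdot)$. In particular, the principal symbol of $\cT d$ is $E(k)/\kappa$, which is \emph{real}.

\subsection{The Lichnerowicz equation}

\begin{Lem}\label{lem:lich}
Let $\Lambda>1$. For continuous $\cA,\cB$ with $0\le\cA\le\Lambda$, $\int_M\cA\dV\ge1/\Lambda$, and $1/\Lambda\le-\cB\le\Lambda$, the first equation in \eqref{eq:main} has a unique positive solution $u\in W^{2,q}(M)$. On this set of coefficients, the map $(\cA,\cB)\mapsto u^{2^*}$ is bounded and Lipschitz from $\cC^0\times\cC^0$ to $W^{2,q}$.
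\end{Lem}

\begin{proof}
The argument is standard, cf.\ \cite{CIP}. Let $-\Delta z+(|V|_{L^\infty}+1)z=\cA$. The Green function is positive, so $z$ lies between two positive constants depending on $\Lambda$. A small multiple of $z$ is a subsolution and a large constant is a supersolution. This gives a solution with $1/C\le u\le C$. It is unique because $s\mapsto\cB s^{2^*-2}+\cA s^{-2^*-2}$ is strictly decreasing. The linearized operator $\mathcal L$ at $u$ satisfies
\[
\mathcal Lu=-(2^*-2)\cB u^{2^*-1}+(2^*+2)\cA u^{-2^*-1}\ge1/C.
\]
By the maximum principle, $\mathcal L$ is invertible and $\mathcal L^{-1}\colon L^\infty\to W^{2,q}$ is uniformly bounded. We conclude by applying the implicit function theorem along segments of coefficients.
\end{proof}

The next lemma quantifies the relation $\rho\approx a$ for large solutions.

\begin{Lem}\label{lem:barrier}
There exist $s_0,C>0$, depending only on $g$, $V$, and a positive lower bound for $b$, with the following property. If \eqref{eq:lich} holds, $0<s\le s_0$, and $0\le a_-\le a\le a_+$ in $B(x,s)$, then
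\[
a_-^2-Cs^{-2}\rho(x)^{2-2/N}\le\rho(x)^2\le a_+^2+Cs^{-2}\rho(x)^{2-2/N}.
\]
In particular, $\rho(x)\le C(a_++s^{-N})$.
\end{Lem}

\begin{proof}
Let $s_0\le1$ be less than half the injectivity radius, and let $t:=1-d(x,\cdot)^2/s^2$. For the upper bound, we may assume $\rho(x)>a_+$. At a maximum point $y$ of $ut^{(N-2)/2}$ in $B(x,s)$, we have $\Delta u/u\le Cs^{-2}t^{-2}$. Moreover, $\rho(y)\ge\rho(x)$ and $\rho(y)^{2/N}t(y)^2\ge\rho(x)^{2/N}$. So \eqref{eq:lich} gives $\rho(x)^{2/N}(1-a_+^2/\rho(x)^2)\le Cs^{-2}$.

For the lower bound, note that $s^2\Delta(t^2)\ge8(1-t)-Ct\ge-C't^2$. At a minimum point $y$ of $u/t^2$, we thus have $\Delta u/u\ge-C's^{-2}$ and $\rho(y)\le\rho(x)$. Now \eqref{eq:lich} gives $a_-^2\le\rho(y)^2+Cs^{-2}\rho(y)^{2-2/N}$.
\end{proof}

\subsection{A fixed point formulation}

Fix data with $(\sigma,\pi)\ne(0,0)$. Given any $\rho\in\cC^1(M)$, define $A$ by \eqref{eq:A}, solve the Lichnerowicz equation with $\cA=c_N(|A|^2+\pi^2)$, and set $\Phi_{\tau,\sigma}(\rho):=u^{2^*}$. Since $|A|_{L^2}\ge|\sigma|_{L^2}$, Lemma \ref{lem:lich} shows that $\Phi_{\tau,\sigma}\colon\cC^1(M)\to\cC^1(M)$ is continuous and compact. The same holds for the homotopies given by continuous paths of such data. By elliptic regularity, the fixed points correspond bijectively to the solutions of \eqref{eq:main}. If $\tau_0$ is constant, then $\Phi_{\tau_0,\sigma}$ is a constant map, whose value we call $\rho_0$.

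\begin{Lem}\label{lem:contr}
Let $\tau_0$ be a constant satisfying (B), and let $R>\|\rho_0\|_{\cC^1}$. If $\|\tau-\tau_0\|_{\cC^{1/3}}$ is sufficiently small, then $\Phi_{\tau,\sigma}$ is a contraction of the ball $\{\|\rho\|_{\cC^1}\le R\}$ into its interior.
\end{Lem}

\begin{proof}
From $\rho\,d\tau=d(\rho(\tau-\tau_0))-(\tau-\tau_0)d\rho$ and (P1), we get
$|\cT(\rho\,d\tau)|_{L^\infty}\le C\|\tau-\tau_0\|_{\cC^{1/3}}\|\rho\|_{\cC^1}$. The claim follows from Lemma \ref{lem:lich}.
\end{proof}

\section{A priori estimates above the exponent \texorpdfstring{$1/3$}{1/3}}\label{S:est}

This section is devoted to the following result.

\begin{Prop}\label{prop:est}
Let $\tau_0$ be a constant satisfying (B), and let $1/3<\alpha<1/2$. There exist $\delta_0,C>0$ such that every solution with $\|\tau-\tau_0\|_{\cC^\alpha}\le\delta_0$ satisfies \eqref{eq:apriori}.
\end{Prop}

We assume $\|\tau-\tau_0\|_{\cC^\alpha}\le\delta\le1$, with $\delta>0$ so small that $b$ is bounded below by a fixed positive number. Constants depend only on $M,g,\psi,U,\tau_0,\alpha$. We embed $M$ isometrically in a Euclidean space, so that tensors become vector-valued functions and can be compared at different points.

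\subsection{The quadratic cancellation}

Let $\cY(x,\lambda)$ be the set of smooth vector fields $Y$ supported in $B(x,\lambda)$ with $|Y|+\lambda|\nabla Y|\le1$. Scales $\lambda$ are always at most $2\operatorname{diam}M$. We write $Y\tau=d\tau(Y)$. Integrating by parts against $\tau-\tau(x)$, we find
\begin{equation}\label{eq:first}
\Bigl|\int_MY\tau\dV\Bigr|\le C\delta\lambda^{N+\alpha-1}\quad\text{for }Y\in\cY(x,\lambda).
\end{equation}
We introduce the seminorm
\[
\tn{\varphi}:=[\varphi]_\alpha+\sup_{x,\lambda}\ \sup_{Y\in\cY(x,\lambda)}\frac{1}{\delta\lambda^{N+2\alpha-1}}\Bigl|\int_M(\varphi-\varphi(x))\,Y\tau\dV\Bigr|
\]
and the vector-valued functions
\[
Z:=\kappa^2\cT d\tau,\qquad\zeta:=(Z,\tau-\tau_0),\qquad\zeta^\ell:=G_\ell\zeta,
\]
where $G_\ell$ acts on each component. By (P1), $\|\zeta\|_{\cC^\alpha}\le C$.

\begin{Lem}\label{lem:model}
For $0<\ell\le1$,
\[
\tn{\zeta^\ell}+\tn{\ell\partial_\ell\zeta^\ell}\le C,\qquad|\zeta^\ell-\zeta|+|\ell\partial_\ell\zeta^\ell|\le C\ell^\alpha,\qquad\ell|\nabla\zeta^\ell|\le C.
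\]
\end{Lem}

\begin{proof}
A mollification $\bar\zeta$ of $\zeta$ at scale $\ell$ satisfies $|\bar\zeta-\zeta|+\ell^2|\Delta\bar\zeta|\le C\ell^\alpha$. By the maximum principle, $|\zeta^\ell-\bar\zeta|\le C\ell^\alpha$. Since $\ell\partial_\ell\zeta^\ell=2G_\ell(\zeta^\ell-\zeta)$, the second estimate follows. The third is the interior gradient estimate.

The components of $\zeta^\ell$ and $\ell\partial_\ell\zeta^\ell$ have the form $Q(\tau-\tau_0)$ with $Q=GP$. Here $G$ is $G_\ell$ or $2(G_\ell^2-G_\ell)$, and $P$ is the identity or a component of $\kappa^2\cT d$. The principal symbol of $P$ is real. Hence, by (P3), $Q$ is bounded in $\Psi^0$ and
\[
Q^*-Q=(P^*-P)G+[P,G]\quad\text{is bounded in }\Psi^{-1},
\]
uniformly in $\ell$. Also, $Q$ preserves real functions and maps constants to constants. The bound on $[Q\tau]_\alpha$ follows from (P1).

For a smooth real function $v$ and a vector field $Y$,
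\[
2\int_MQv\;Yv\dV=\int_Mv\,\bigl([Q,Y]+(Q^*-Q)Y-(\Div Y)Q\bigr)v\dV.
\]
Each of the three operators on the right has norm at most $C\|Y\|_{\cC^1}$ on $L^2$. For the second, use $Yv=\Div(vY)-v\Div Y$. For the first, write $Y$ as a finite sum of fields $hX$, with $X$ taken from a fixed family, and apply (P2) to
\[
[Q,hX]v=[QX,h]v+h[Q,X]v-Q((Xh)v).
\]
Therefore
\begin{equation}\label{eq:comm}
\Bigl|\int_MQv\;Yv\dV\Bigr|\le C\|Y\|_{\cC^1}|v|_{L^2}^2.
\end{equation}

Now let $Y\in\cY(x,\lambda)$. Split $\tau-\tau(x)=v+v'$, where $v=\chi\cdot(\tau-\tau(x))$ and $\chi$ is a cut-off function equal to $1$ in $B(x,2\lambda)$ and supported in $B(x,3\lambda)$. Then $\|v\|_{\cC^\alpha}\le C\delta$ and $|v|_{L^2}\le C\delta\lambda^{N/2+\alpha}$. The same bounds hold for $Qv$, and together they give $|Qv(x)|\le C\delta\lambda^\alpha$. By the kernel estimates, in $B(x,\lambda)$ we have
\[
|\nabla Qv'|\le C\delta\int_{M\setminus B(x,2\lambda)}d(x,\cdot)^{\alpha-N-1}\dV\le C\delta\lambda^{\alpha-1}.
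\]
So $Q\tau-Q\tau(x)=Qv+h$, with $|h|+\lambda|\nabla h|\le C\delta\lambda^\alpha$ in $B(x,\lambda)$. Since $Y\tau=Yv$, we can apply \eqref{eq:comm} to the first term and \eqref{eq:first} to the field $hY$. Both contributions are at most $C\delta^2\lambda^{N+2\alpha-1}$.
\end{proof}

\subsection{Local expansion of the conformal factor}

Fix a solution and put
\[
\mathcal R(x,y):=A(y)-A(x)-\rho(x)(Z(y)-Z(x)),\qquad
\cN:=1+\|\pi\|_{\cC^1}+|A|_{L^\infty}+\sup_{x\ne y}\frac{|\mathcal R(x,y)|}{d(x,y)^{2\alpha}}.
\]
The number $\cN$ is finite because the solution is smooth. Our goal is to bound it, so we may assume that it exceeds a large fixed constant. By Lemma \ref{lem:barrier}, $\rho\le C\cN$. Consequently, $\|A\|_{\cC^\alpha}+\|a\|_{\cC^\alpha}\le C\cN$.

We set $r_*:=\cN^{-1/(N+2\alpha)}$ and define the following functions on $M$:
\[
\mu:=a+r_*^{-N},\qquad r:=\mu^{-1/N},\qquad\theta:=\Bigl(\frac r{r_*}\Bigr)^{N+2\alpha},\qquad\ell:=\frac{\kappa r}{b},\qquad m:=\frac{(A,-\kappa^2\tau a)}{b^2}.
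\]
The length $\ell(x)\le1$ is the scale below which the Laplacian smooths $\rho$ near $x$. The definitions give
\begin{equation}\label{eq:scales}
\theta\le1,\qquad\mu\theta=\cN r^{2\alpha},\qquad|m|\le C\mu\le C\cN,\qquad r^{2\alpha}\le C\theta,\qquad0\le1-\frac a\mu\le\theta^{1/2}.
\end{equation}
Since $\min\{s,t\}|\log(s/t)|\le|s-t|$ for $s,t>0$, we also have
\begin{equation}\label{eq:m}
|m(y)-m(x)|+\min\{|m(x)|,|m(y)|\}\Bigl|\log\frac{\ell(y)}{\ell(x)}\Bigr|\le C\cN d(x,y)^\alpha.
\end{equation}
For $x\in M$, consider the functions
\[
\Xi_x:=m(x)\cdot\zeta^{\ell(x)},\qquad\Gamma_x:=m(x)\cdot(\zeta^{\ell(x)}-\zeta),\qquad p_x:=\rho(x)+\Xi_x-\Xi_x(x).
\]
To compare them at two points, we vary $\ell$ while keeping the shorter of the vectors $m(x),m(y)$ fixed, and then we vary $m$. Lemma \ref{lem:model} and \eqref{eq:m} yield
\begin{equation}\label{eq:Xi}
\begin{gathered}
\tn{\Xi_x}\le C\cN,\qquad\tn{\Xi_y-\Xi_x}\le C\cN d(x,y)^\alpha,\\
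|\Gamma_y-\Gamma_x|_{L^\infty}\le C\cN d(x,y)^\alpha(r(x)+r(y))^\alpha.
\end{gathered}
\end{equation}

\begin{Lem}\label{lem:exp}
For all $x,y\in M$, there holds $|\rho(y)-p_x(y)|\le C\cN d(x,y)^{2\alpha}$.
\end{Lem}

\begin{proof}
We write $d=d(x,y)$ and divide the proof into four steps.

\textbf{Step 1: expansion of $a$.} For Euclidean vectors $\xi,z$, we have
\[
\Bigl|\,\bigl|\xi+|\xi|z\bigr|-|\xi|-\xi\cdot z\Bigr|\le C|\xi||z|^2.
\]
This follows from Taylor's formula if $|z|\le1/2$, and from the triangle inequality otherwise. We apply it with $\xi=(A,\pi)(x)$ and $z=(Z(y)-Z(x),0)/b(x)$, and we expand $1/b$ to first order in $\tau$. This gives
\begin{equation}\label{eq:a2}
a(y)=a(x)+m(x)\cdot(\zeta(y)-\zeta(x))+O\bigl(\cN d^{2\alpha}+|\rho(x)-a(x)|d^\alpha\bigr).
\end{equation}
As $\cN r_*^{2\alpha}=r_*^{-N}$, Lemma \ref{lem:barrier} with $s=r_*$ gives $\rho(x)\le C\mu(x)+Cr_*^\alpha\rho(x)$. Since $r_*$ is small, we obtain
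\begin{equation}\label{eq:a1}
\rho\le C\mu\qquad\text{and}\qquad|a(y)-a(x)|\le C(\mu(x)d^\alpha+\cN d^{2\alpha}).
\end{equation}
In particular,
\begin{equation}\label{eq:slow}
\mu\le C\mu(x)\quad\text{in }B(x,3r(x)).
\end{equation}

In the next two steps, $x$ is fixed and $\mu,r,\theta,\ell,m$ denote the values at $x$. We shall prove that
\begin{gather}
|\rho(x)-a(x)|\le C\cN r^\alpha,\label{eq:i}\\
|\rho(x)-a(x)-\Gamma_x(x)|\le C\cN r^{2\alpha},\label{eq:ii}\\
|\nabla(\rho-\Xi_x)|\le C\cN r^{2\alpha-1}\quad\text{in }B(x,r).\label{eq:iii}
\end{gather}

\textbf{Step 2: the case $\theta\le\theta_0$, where $\theta_0$ is a small constant.} Let $s:=r\theta^{-1/4}$, $\Omega:=B(x,s)$, and $h:=(1+d(x,\cdot)^2/r^2)^{1/2}$. By \eqref{eq:scales}, $2r\le s\le s_0$. By \eqref{eq:scales} and \eqref{eq:a1},
\[
|a/\mu-1|+|b/b(x)-1|\le C\theta^{1/2}h\le C\theta^{1/4}\quad\text{in }B(x,2s).
\]
Lemma \ref{lem:barrier}, applied at each point of $\Omega$, gives $|\rho/\mu-1|\le C\theta^{1/4}$ in $\Omega$. Put
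\[
w:=2^*\bigl((\rho/\mu)^{1/2^*}-1\bigr),\qquad\text{so that}\qquad\rho=\mu(1+w+O(w^2)).
\]
Since $2^*c_N=1/(2\kappa^2)$, expanding \eqref{eq:lich} we find
\begin{equation}\label{eq:w}
(1-\ell^2\Delta)w=a/\mu-1+O(w^2+\theta h^2)\quad\text{in }\Omega.
\end{equation}

We use the following comparison principle for $j\in\{1,2\}$. \emph{If $|D|\le C$ and $|cD-\ell^2\Delta D|\le C(\theta^{1/2}h^2)^j$ in $\Omega$ for some function $c\ge1/2$, then $|D|\le C'(\theta^{1/2}h^2)^j$ in $\Omega$.} Indeed, $\ell^2\Delta(\Lambda+h^2)^j\le\frac14(\Lambda+h^2)^j$ for a large constant $\Lambda$, and $\theta^{1/2}h^2\ge1$ on $\partial\Omega$. So a multiple of $\theta^{j/2}(\Lambda+h^2)^j$ is a barrier.

Since $|w|\le C\theta_0^{1/4}$, the term $O(w^2)$ in \eqref{eq:w} can be absorbed in the coefficient $c$. The case $j=1$ gives $|w|\le C\theta^{1/2}h^2$ in $\Omega$, and then $r|\nabla w|\le C\theta^{1/2}$ in $B(x,r)$ by the interior gradient estimate. As $\mu\theta^{1/2}=(\mu\cN)^{1/2}r^\alpha\le C\cN r^\alpha$, we get \eqref{eq:i}.

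By \eqref{eq:i}, the error in \eqref{eq:a2} is $O(\mu\theta h)$. Hence the bounded function
\[
D:=1+w-\frac{a(x)+m\cdot(\zeta^\ell-\zeta(x))}{\mu}
\]
satisfies $(1-\ell^2\Delta)D=O(\theta h^4)$ in $\Omega$. The case $j=2$ and the gradient estimate give $|D|+r|\nabla D|\le C\theta$ in $B(x,r)$. The function $\rho/\mu-1-w$ satisfies the same bound, because it is a smooth function of $w$ vanishing to second order at $0$. Adding the two functions and multiplying by $\mu$, we obtain \eqref{eq:ii} and \eqref{eq:iii}.

\textbf{Step 3: the case $\theta>\theta_0$.} Now $\mu\le C\cN r^{2\alpha}$, so \eqref{eq:i} and \eqref{eq:ii} follow from $\rho\le C\mu$. Moreover, $|\nabla\Xi_x|\le C\mu/r$. It remains to show that $|\nabla\rho|\le C\mu/r$ in $B(x,r)$.

By \eqref{eq:slow} and \eqref{eq:lich}, the function $v:=(\rho/\mu)^{1/2^*}$ satisfies
\[
0<v\le C_0,\qquad-Cv\le-r^2\Delta v\le Cv^{-2^*-1}\quad\text{in }B(x,3r).
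\]
Fix $z\in B(x,r)$. Let $k:=2^*+2$ and $t:=t_0(v(z)/C_0)^{k/2}$, with $t_0\le1$ to be chosen. In the metric $(tr)^{-2}g$, the function $\widetilde v:=v/v(z)$ satisfies
\[
-C\widetilde v\le-\Delta\widetilde v\le Ct_0^2\,\widetilde v^{1-k},\qquad\text{hence}\qquad-\Delta(\widetilde v^k)\le Ct_0^2,
\]
in the unit ball $B_1$ centered at $z$. We apply the local maximum principle with exponent $1/k$ to $\widetilde v^k$, and the weak Harnack inequality to $\widetilde v$ \cite[Theorems 9.20 and 8.18]{GT}. We get
\[
\sup_{B_{1/4}}\widetilde v^k\le C\Bigl(\int_{B_{1/2}}\widetilde v\Bigr)^k+Ct_0^2\le C\inf_{B_{1/4}}\widetilde v^k+Ct_0^2.
\]
Since $\widetilde v(z)=1$, for a small fixed $t_0$ this gives $1/C\le\widetilde v\le C$ in $B_{1/4}$. Thus $|\nabla\widetilde v(z)|\le C$. In the original metric, $r|\nabla v(z)|\le Cv(z)^{-2^*/2}$, and so $r|\nabla\rho(z)|\le C\mu v(z)^{2^*/2-1}\le C\mu$.

\textbf{Step 4: conclusion.} If $d\le r(x)$, the lemma follows from \eqref{eq:iii}, because $2\alpha<1$. Let $d>r(x)$. Then $r(y)\le Cd$: either $r(y)\le d$, or \eqref{eq:slow} at $y$ gives $r(y)\le Cr(x)$. We use \eqref{eq:ii} at $x$ and at $y$, together with \eqref{eq:a2} and \eqref{eq:i}, to get
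\[
\rho(y)-p_x(y)=\Gamma_y(y)-\Gamma_x(y)+O(\cN d^{2\alpha}).
\]
The last estimate in \eqref{eq:Xi} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:est}]
\textbf{Step 1: the product $\rho\,d\tau$.} We claim that
\begin{equation}\label{eq:prod}
\Bigl|\int_M(\rho-\rho(x))\,Y\tau\dV\Bigr|\le C\delta\cN\lambda^{N+2\alpha-1}\quad\text{for }Y\in\cY(x,\lambda).
\end{equation}
For $y,z\in M$, we have
\[
p_y-p_z=\rho(y)-p_z(y)+(\Xi_y-\Xi_z)-(\Xi_y-\Xi_z)(y).
\]
Hence Lemma \ref{lem:exp}, \eqref{eq:first}, and \eqref{eq:Xi} give
\begin{equation}\label{eq:coh}
\Bigl|\int_M(p_y-p_z)\,Y'\tau\dV\Bigr|\le C\delta\cN s^{N+3\alpha-1}\quad\text{if }Y'\in\cY(y,s)\text{ and }d(y,z)\le2s.
\end{equation}
For $j\ge0$, let $\lambda_j:=2^{-j}\lambda$ and let $M_j$ be a maximal $(\lambda_j/2)$-separated subset of $M$. Take a partition of unity $(\chi_{j,y})_{y\in M_j}$, with $\chi_{j,y}$ supported in $B(y,\lambda_j)$ and $|\nabla\chi_{j,y}|\le C/\lambda_j$. By Lemma \ref{lem:exp}, $\rho^{(j)}:=\sum_y\chi_{j,y}p_y$ converges uniformly to $\rho$. Moreover,
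\[
\rho^{(j+1)}-\rho^{(j)}=\sum_{y\in M_{j+1},\,z\in M_j}\chi_{j+1,y}\,\chi_{j,z}\,(p_y-p_z),
\]
and at most $C2^{jN}$ of these terms are nonzero somewhere in $B(x,\lambda)$. So \eqref{eq:coh} gives
\[
\Bigl|\int_M(\rho^{(j+1)}-\rho^{(j)})\,Y\tau\dV\Bigr|\le C\delta\cN\lambda^N\lambda_j^{3\alpha-1}.
\]
The difference $\rho^{(0)}-p_x$ is estimated in the same way. Since $3\alpha>1$, we can sum over $j$ and obtain $|\int_M(\rho-p_x)Y\tau\dV|\le C\delta\cN\lambda^{N+3\alpha-1}$. Together with $\tn{\Xi_x}\le C\cN$, this proves \eqref{eq:prod}.

\textbf{Step 2: closing the estimate.} By \eqref{eq:A}, $A=H+\kappa^2\cT(\rho\,d\tau)$, with $\|H\|_{\cC^{2\alpha}}\le C(\|\sigma\|_{\cC^1}+|\pi|_{L^\infty})$. We decompose the kernel of $\kappa^2\cT$ dyadically. By (P1), each component of $\kappa^2(\cT\omega)(x)$ equals $\sum_\lambda\int_M\omega(K_x^\lambda)\dV$, where $\lambda=2^{-j}\operatorname{diam}M$, $j\ge0$, and
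\[
K_x^\lambda\in C\lambda^{1-N}\cY(x,\lambda),\qquad K_y^\lambda-K_x^\lambda\in Cd\lambda^{-N}\cY(x,2\lambda)\quad\text{if }d:=d(x,y)\le\lambda.
\]
From \eqref{eq:first} and \eqref{eq:prod}, $|A-H|\le C\delta\cN\sum_\lambda\lambda^\alpha\le C\delta\cN$. Next, componentwise,
\[
\mathcal R(x,y)=H(y)-H(x)+\sum_\lambda\int_M(\rho-\rho(x))\,(K_y^\lambda-K_x^\lambda)\tau\dV.
\]
By \eqref{eq:prod}, a term with $\lambda\ge d$ is at most $C\delta\cN d\lambda^{2\alpha-1}$. For $\lambda<d$, we treat the two kernels separately, and for $K_y^\lambda$ we write $\rho-\rho(x)=(\rho-\rho(y))+(\rho(y)-\rho(x))$. Lemma \ref{lem:exp} and \eqref{eq:Xi} give $[\rho]_\alpha\le C\cN$, so such a term is at most $C\delta\cN(\lambda^{2\alpha}+d^\alpha\lambda^\alpha)$. The whole sum is therefore at most $C\delta\cN d^{2\alpha}$. We conclude that
\[
\cN\le C(1+\|\sigma\|_{\cC^1}+\|\pi\|_{\cC^1})+C\delta\cN.
\]
For small $\delta$, the last term is absorbed. Since $\rho+|A|\le C\cN$, this proves \eqref{eq:apriori}.
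\end{proof}

\section{\texorpdfstring{$\eps$}{epsilon}-oscillations}\label{S:eps}

In this section, $\Sigma$ is a fixed finite-dimensional space of smooth TT-tensors, and all $2$-tensors are symmetric and trace-free.

\begin{Def}
A \emph{force} is a map $F$ that assigns a covector $F(x,A)$ to each tensor $A$ at $x\in M$. We require $F$ to be measurable in $x$, continuous and positively homogeneous of degree one in $A$, and to satisfy $|F(x,A)|\le C|A|$. We say that $F$ is \emph{obstructing} if $A=0$ is the only $W^{1,q}$ solution of
\begin{equation}\label{eq:limit}
\Div A=F(x,A),\qquad(1-\Pi)A\in\Sigma.
\end{equation}
\end{Def}

For $\tau$ satisfying (B), let $\omega_\tau:=\kappa\,d\tau/b$. In vacuum, for $\Sigma=\{0\}$ and $F=\kappa|A|\omega_\tau$, equation \eqref{eq:limit} is the limit equation of \cite{DGH}. Our goal is the following.

\begin{Prop}\label{prop:obs}
For every $\tau_0$ satisfying (B) and every $\delta>0$, there exists $\tau$ satisfying (B) such that $\|\tau-\tau_0\|_{\cC^{1/3}}<\delta$ and the force $\kappa|A|\omega_\tau$ is obstructing.
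\end{Prop}

We start with a stability property.

\begin{Lem}\label{lem:open}
Let $F$ be obstructing. Let $(F_n)_n$ be forces such that $\sup_{|A|=1}|F_n(x,A)-F(x,A)|$ is uniformly bounded and tends to $0$ for a.e.\ $x$. Then $F_n$ is obstructing for large $n$.
\end{Lem}

\begin{proof}
Otherwise, along a subsequence, there are solutions $A_n$ with $|A_n|_{L^\infty}=1$. The tensors $(1-\Pi)A_n\in\Sigma$ are bounded in $L^2$, and $\Pi A_n=\cT F_n(\cdot,A_n)$ is bounded in $W^{1,q}$. So $(A_n)_n$ is bounded in $W^{1,q}$, and a subsequence converges uniformly to a nonzero solution of \eqref{eq:limit}.
\end{proof}

\subsection{The cubic average}

Given a tensor $B$, write $e(k):=B\cdot E(k)=B(k,k)/(\kappa|k|^2)$. For independent covectors $k,l$, put
\begin{equation}\label{eq:gamma}
\gamma(k,l):=\kappa e(k)\,B\cdot S(k+l,l)+\kappa e(l)\,B\cdot S(k+l,k)+|B|^2E(k)\cdot E(l)-e(k)e(l).
\end{equation}
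For independent $k_1,k_2$, and $k_3:=-k_1-k_2$, define the covector
\[
\cQ(k_1,k_2;B):=\gamma(k_1,k_2)k_3+\gamma(k_2,k_3)k_1+\gamma(k_3,k_1)k_2,
\]
which is quadratic in $B$.

A \emph{wave} $\sw=(\beta,\phi_1,\phi_2)$ consists of two smooth functions $\phi_1,\phi_2$ with pointwise independent differentials on an open set $\Omega\subset M$, and of an amplitude $\beta\in\cC_0^\infty(\Omega)$. With $\phi_3:=-\phi_1-\phi_2$, we associate with $\sw$ the functions and the force
\[
f_{\sw,\eps}:=-2\eps^{1/3}\beta\sum_{j=1}^3\sin\frac{\phi_j}\eps,\qquad
F_\sw(x,A):=2\kappa\beta^3\,\frac{\cQ(d\phi_1,d\phi_2;A)}{|A|},\quad F_\sw(x,0):=0.
\]

\begin{Lem}\label{lem:avg}
Let $F$ be a force and $\sw$ a wave such that $F+F_\sw$ is obstructing. Let $\omega_\eps$ be one-forms such that $|\omega_\eps-df_{\sw,\eps}|_{L^\infty}\to0$ as $\eps\to0^+$. Then $F+\kappa|A|\omega_\eps$ is obstructing for every sufficiently small $\eps$.
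\end{Lem}

\begin{proof}
Suppose that, along a sequence $\eps\to0^+$, there are $A=A_\eps\in W^{1,q}$ with
\[
\Div A=F(x,A)+\kappa|A|\omega_\eps,\qquad(1-\Pi)A\in\Sigma,\qquad|A|_{L^\infty}=1.
\]

\textbf{Step 1: removing the oscillations.} Let $\eta:=\eps^{1/3}$. In the sums below, $\phi,\phi',\phi''$ range over $\{\pm\phi_1,\pm\phi_2,\pm\phi_3\}$. We put $c_{\pm\phi_j}:=\pm i$, $k:=d\phi$, and $l:=d\phi'$. Then
\[
\omega_\eps=\eta^{-2}\vartheta+o(1),\qquad\vartheta:=\beta\sum_\phi ic_\phi\,k\,\mathrm e^{i\phi/\eps}.
\]
Define the real, uniformly bounded tensors
\[
Z_1:=\beta\sum_\phi c_\phi E(k)\,\mathrm e^{i\phi/\eps},\qquad
Z_2[B]:=\kappa\beta^2\sum_{\phi+\phi'\ne0}c_\phi c_{\phi'}\,e(k)\,S(k+l,l)\,\mathrm e^{i(\phi+\phi')/\eps},
\]
where $Z_2[B]$ is linear in $B$. The map $B\mapsto\eta|B|Z_1+\eta^2Z_2[B]$ has Lipschitz constant $O(\eta)$ in each fiber, and it is locally Lipschitz in $(x,B)$. So there is a unique $B=B_\eps\in W^{1,q}$ such that
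\[
A=B+D,\qquad D:=\eta|B|Z_1+\eta^2Z_2[B],
\]
and $|A-B|\le C\eta$. By homogeneity and Taylor's formula,
\[
|A|=|B|+\eta B\cdot Z_1+\eta^2J+O(\eta^3),\qquad
J:=\frac{B\cdot Z_2[B]+\frac12|B|^2|Z_1|^2-\frac12(B\cdot Z_1)^2}{|B|},
\]
with $J:=0$ where $B=0$. On the other hand, $E(k)k=\kappa k$ and $S(k+l,l)(k+l)=l$ give
\[
\Div D=\kappa\eta^{-2}(|B|+\eta B\cdot Z_1)\vartheta+O\bigl(\eta(|B|+|\nabla B|)\bigr).
\]
Here we used the quadratic cancellation: the terms of $(B\cdot Z_1)\vartheta$ with $\phi'=-\phi$ add up to $-i\beta^2\sum_\phi e(k)k$, which is zero because $e$ is even. Subtracting, we obtain
\begin{equation}\label{eq:B}
\Div B=F(x,A)+\kappa J\vartheta+o(1)+O(\eta|\nabla B|).
\end{equation}

\textbf{Step 2: compactness.} By \eqref{eq:ES}, $D/\eta$ is a finite sum of terms $hT\mathrm e^{i\chi/\eps}$, where $h$ is a function with $\|h\|_{W^{1,q}}\le C\|B\|_{W^{1,q}}$ and
\[
T=d\chi\otimes Y+Y\otimes d\chi-\tfrac2N(d\chi\cdot Y)g.
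\]
The phase $\chi$ and the field $Y$ are smooth and independent of $\eps$, and $Y$ has compact support in $\Omega$. Let $\bar h$ be a mollification of $h$ at scale $\eps$, so that
\[
\eps^{-1}|h-\bar h|_{L^q}+\|\bar h\|_{W^{1,q}}+\eps\|\bar h\|_{W^{2,q}}\le C\|h\|_{W^{1,q}}.
\]
Then
\[
hT\mathrm e^{i\chi/\eps}-L\bigl(-i\eps\bar hY\mathrm e^{i\chi/\eps}\bigr)=\bigl((h-\bar h)T+i\eps L(\bar hY)\bigr)\mathrm e^{i\chi/\eps},
\]
and the $W^{1,q}$ norm of the right-hand side is at most $C\|h\|_{W^{1,q}}$. Since $(1-\Pi)L=0$, we get $\|(1-\Pi)D\|_{W^{1,q}}\le C\eta\|B\|_{W^{1,q}}$. Now
\[
B=\cT\Div B+(1-\Pi)A-(1-\Pi)D,
\]
so \eqref{eq:B} gives $\|B\|_{W^{1,q}}\le C+C\eta\|B\|_{W^{1,q}}$. Along a subsequence, $B_\eps$ therefore converges to some $B_0$, uniformly and weakly in $W^{1,q}$. Also $A_\eps\to B_0$ uniformly. Hence $|B_0|_{L^\infty}=1$ and $(1-\Pi)B_0\in\Sigma$.

\textbf{Step 3: passing to the limit.} The one-form $\kappa J\vartheta$ equals
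\[
\frac{\kappa\beta^3}{|B|}\sum_{\phi,\phi',\phi''}ic_\phi c_{\phi'}c_{\phi''}\Bigl[\kappa e(k)B\cdot S(k+l,l)+\tfrac12|B|^2E(k)\cdot E(l)-\tfrac12e(k)e(l)\Bigr]d\phi''\,\mathrm e^{i(\phi+\phi'+\phi'')/\eps},
\]
where the first term in brackets is omitted if $\phi+\phi'=0$. The coefficients of the exponentials converge uniformly. A nonzero integer combination of $\phi_1,\phi_2$ has no critical points, so the terms with $\phi+\phi'+\phi''\ne0$ tend weakly to $0$. The remaining triples are the permutations of $\pm(\phi_1,\phi_2,\phi_3)$, for which $ic_\phi c_{\phi'}c_{\phi''}=\pm1$. The bracket is unchanged under $(k,l)\mapsto(-k,-l)$, and its values at $(k,l)$ and $(l,k)$ add up to $\gamma(k,l)$. Thus $\kappa J\vartheta\rightharpoonup F_\sw(\cdot,B_0)$. By \eqref{eq:B}, $\Div B_0=(F+F_\sw)(x,B_0)$, a contradiction.
\end{proof}

The cubic average can push in any prescribed direction, whatever the tensor $B$ is.

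\begin{Lem}\label{lem:pos}
Let $\xi,\nu_2,\dots,\nu_N$ be an orthonormal basis of $T_x^*M$. For sufficiently large $t$, the quadratic form
\[
B\mapsto\sum_{j=2}^N\cQ(t\nu_j,-t\nu_j-\xi;B)\cdot\xi
\]
is positive definite.
\end{Lem}

\begin{proof}
Let $\nu=\nu_j$, $k_1=t\nu$, $k_2=-t\nu-\xi$, and $k_3=\xi$. Then $\cQ\cdot\xi=\gamma(k_1,k_2)-\gamma(k_3,k_1)$. Using $S(k+l,l)=E(k+l)/\kappa-S(k+l,k)$, we rewrite \eqref{eq:gamma} as
\[
\gamma(k,l)=\kappa\bigl(e(l)-e(k)\bigr)B\cdot S(k+l,k)+e(k)\bigl(e(k+l)-e(l)\bigr)+|B|^2E(k)\cdot E(l).
\]
As $t\to+\infty$, we have
\begin{gather*}
\kappa(e(k_2)-e(k_1))=2B(\xi,\nu)/t+O(t^{-2}),\qquad B\cdot S(k_1+k_2,k_1)=-2tB(\xi,\nu),\\
S(k_3+k_1,k_3)=O(1/t),\qquad E(\xi)\cdot E(\nu)=-1/(N-1).
\end{gather*}
Therefore
\[
\gamma(k_1,k_2)\to-4B(\xi,\nu)^2+e(\nu)(e(\xi)-e(\nu))+|B|^2,\qquad\gamma(k_3,k_1)\to-\frac{|B|^2}{N-1},
\]
and so
\[
\kappa^2\cQ\cdot\xi\to|B|^2-4\kappa^2B(\xi,\nu)^2+B(\nu,\nu)B(\xi,\xi)-B(\nu,\nu)^2.
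\]
We sum over $j$ and write $B$ in the given basis. Since $B$ is trace-free and $2\kappa^2\ge1$, the sum of the limits is
\[
(N-1)|B|^2-4\kappa^2\sum_{j=2}^NB_{1j}^2-\sum_{j=1}^NB_{jj}^2\ge(N-1-2\kappa^2)|B|^2=\frac{(N-1)(N-2)}{N}|B|^2.
\]
This is positive definite because $N\ge3$.
\end{proof}

\subsection{Construction of the mean curvature}

We shall test \eqref{eq:limit} against a vector field. The next lemma deals with its zeros, which the topology of $M$ may force.

\begin{Lem}\label{lem:X}
There exist a smooth vector field $X$ with finitely many zeros and $C_X>0$ such that
\[
\Bigl|\int_M\Div A\cdot X\dV\Bigr|\le C_X\int_M|A||X|\dV
\]
for every $A\in W^{1,q}$ with $(1-\Pi)A\in\Sigma$.
\end{Lem}

\begin{proof}
Let $X$ be the gradient of a Morse function, with zeros $x_1,\dots,x_n$. We claim that a smooth TT-tensor that is $L^2$-orthogonal to $\Sigma$ can take arbitrary values at these points.

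The attainable $n$-tuples of values form a linear subspace of a finite-dimensional space, hence a closed set. Let $T_0$ be a tensor at $x_j$ with $T_0k=0$ for some $k\ne0$. Near $x_j$, choose a function $\chi$ without critical points such that $\chi(x_j)=0$ and $d\chi(x_j)=k$. Extend $T_0$ to a smooth tensor $T$ supported near $x_j$ with $T\,d\chi=0$, and put $T_\eps:=T\cos(\chi/\eps)$. Both $T_\eps$ and $\Div T_\eps=(\Div T)\cos(\chi/\eps)$ tend weakly to $0$ in $L^q$. As $\cT\colon L^q\to\cC^0$ is compact, $\Pi T_\eps\to0$ uniformly. The orthogonal projection of $T_\eps$ onto $\Sigma$ also tends to $0$. Subtracting both from $T_\eps$, we see that the $n$-tuple equal to $T_0$ at $x_j$ and to $0$ at the other points is attainable. Since $N\ge3$, the tensors with nontrivial kernel span all trace-free symmetric tensors. The claim follows.

Choose such a TT-tensor $\sigma'$ that agrees with $LX$ at every $x_j$. The zeros of $X$ are nondegenerate, so $|LX-\sigma'|\le C|X|$. Moreover, $\sigma'$ is orthogonal to $\Pi A$ and to $(1-\Pi)A$. Hence
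\[
\Bigl|\int_M\Div A\cdot X\dV\Bigr|=\frac12\Bigl|\int_MA\cdot(LX-\sigma')\dV\Bigr|\le C\int_M|A||X|\dV.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obs}]
\textbf{Step 1: an obstructing sum of cubic averages.} Let $(x,\xi)$ be a point of the unit sphere bundle. Near $x$, choose $N-1$ pairs of phases whose differentials at $x$ are those in Lemma \ref{lem:pos}. The positivity in that lemma persists in a neighborhood of $(x,\xi)$. By compactness, we find finitely many pairs $(\phi_1^i,\phi_2^i)$ and smooth functions $\bar\beta_i\ge0$ on the sphere bundle, compactly supported over the domains of the corresponding phases, such that
\[
\sum_i2\kappa\bar\beta_i(x,\xi)^3\,\cQ(d\phi_1^i,d\phi_2^i;A)\cdot\xi\ge|A|^2\quad\text{for all }(x,\xi)\text{ and }A.
\]
Take $X$ from Lemma \ref{lem:X} and $\Lambda>C_X+\kappa|\omega_{\tau_0}|_{L^\infty}$. The amplitudes $\beta_i:=\Lambda^{1/3}\bar\beta_i(x,X/|X|)$ are bounded, and they are smooth away from the zeros of $X$. The force
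\[
F_*(x,A):=\kappa|A|\omega_{\tau_0}+\sum_i2\kappa\beta_i^3\,\frac{\cQ(d\phi_1^i,d\phi_2^i;A)}{|A|}
\]
satisfies $F_*(x,A)\cdot X\ge(\Lambda-\kappa|\omega_{\tau_0}|_{L^\infty})|A||X|$. By Lemma \ref{lem:X}, it is obstructing. By Lemma \ref{lem:open}, it remains so if we cut off the amplitudes in sufficiently small balls around the zeros of $X$. We have thus found finitely many waves $\sw_i$ such that $\kappa|A|\omega_{\tau_0}+\sum_iF_{\sw_i}$ is obstructing.

Let $n$ be a large integer. We replace each wave by $n$ copies of it, with the amplitude multiplied by $n^{-1/3}$. This does not change $\sum_iF_{\sw_i}$. We call the new list $\sw_1,\dots,\sw_I$.

\textbf{Step 2: the H\"older norm.} Let $\eps_1\le1$ and $0<\eps_{i+1}\le\eps_i/2$. Put $f_0:=0$ and $f_j:=\sum_{i\le j}f_{\sw_i,\eps_i}$. With $C$ independent of $n$, we have
\[
|f_{\sw_i,\eps_i}|\le Cn^{-1/3}\eps_i^{1/3},\qquad|df_{\sw_i,\eps_i}|\le Cn^{-1/3}\eps_i^{-2/3}.
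\]
Since $\sum_i\min\{\eps_i^{1/3},s\eps_i^{-2/3}\}\le Cs^{1/3}$ for all $s>0$, it follows that
\begin{equation}\label{eq:holder}
\|f_j\|_{\cC^{1/3}}\le Cn^{-1/3}
\end{equation}
for every $j$ and every such choice of the $\eps_i$.

For small $|s|$, define the smooth function $\Theta(x,s)$ by
\[
\kappa\,\partial_s\Theta=\sqrt{\kappa^2\Theta^2-2U(\psi(x))},\qquad\Theta(x,0)=\tau_0(x).
\]
If $f$ is smooth and uniformly small, then $\tau[f]:=\Theta(\cdot,f)$ satisfies (B), and
\begin{equation}\label{eq:omega}
\omega_{\tau[f]}=df+\omega'(x,f)
\end{equation}
for a fixed smooth family of one-forms $\omega'(x,s)$. By \eqref{eq:holder}, we can fix $n$ so large that every $\tau[f_j]$ is defined and $\|\tau[f_j]-\tau_0\|_{\cC^{1/3}}<\delta$.

\textbf{Step 3: choice of the wavelengths.} We choose $\eps_1,\eps_2,\dots$ successively so that
\[
\kappa|A|\omega_{\tau[f_j]}+\sum_{i>j}F_{\sw_i}
\]
is obstructing for every $j$. For $j=0$, this is Step 1. Suppose that it holds for $j-1$. By \eqref{eq:omega}, the one-form
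\[
\omega_\eps:=\omega_{\tau[f_{j-1}+f_{\sw_j,\eps}]}-\omega_{\tau[f_{j-1}]}
\]
equals $df_{\sw_j,\eps}+O(\eps^{1/3})$. Lemma \ref{lem:avg}, with $F=\kappa|A|\omega_{\tau[f_{j-1}]}+\sum_{i>j}F_{\sw_i}$, shows that every sufficiently small $\eps_j$ is suitable. The function $\tau:=\tau[f_I]$ has the required properties.
\end{proof}

\section{Proof of the main results}\label{S:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume $\alpha<1/2$. Proposition \ref{prop:est} provides $\delta_0$ and \eqref{eq:apriori}. Fix $(\sigma,\pi)\ne(0,0)$. By \eqref{eq:apriori} and Lemma \ref{lem:lich}, there is $R>0$ such that every fixed point of $\Phi_{\tau,\sigma}$ satisfies $\|\rho\|_{\cC^1}<R$, for every $\tau$ with $\|\tau-\tau_0\|_{\cC^\alpha}\le\delta_0$. So the Leray--Schauder degree of $\mathrm{Id}-\Phi_{\tau_0+s(\tau-\tau_0),\sigma}$ on the ball of radius $R$ does not depend on $s\in[0,1]$. For $s=0$ it equals $1$, since $\Phi_{\tau_0,\sigma}$ is constant. Hence a solution exists. Uniqueness follows from Lemma \ref{lem:contr}, applied with this $R$.
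\end{proof}

\begin{proof}[Proof of Theorem \ref{th:non}]
Let $\tau$ be given by Proposition \ref{prop:obs}. By Lemma \ref{lem:open}, the conclusions of that proposition also hold for smooth functions close to $\tau$ in $\cC^1$, and they are all that we use.

Fix $\pi$. We claim that $|A|_{L^\infty}$ is bounded on the set of all solutions with $\sigma\in\Sigma$. Otherwise, there are solutions with $\sigma_n\in\Sigma$ and $t_n:=|A_n|_{L^\infty}\to+\infty$. We have $|\sigma_n|_{L^2}\le|A_n|_{L^2}\le Ct_n$, and $\rho_n\le Ct_n$ by Lemma \ref{lem:barrier}. By \eqref{eq:A}, $A_n/t_n$ is bounded in $W^{1,q}$. Along a subsequence, it converges uniformly to some $A\in W^{1,q}$ with $|A|_{L^\infty}=1$ and $(1-\Pi)A\in\Sigma$. Hence $a_n/t_n\to|A|/b$ uniformly. We divide the inequalities of Lemma \ref{lem:barrier} by $t_n^2$, and we let first $n\to+\infty$ and then $s\to0^+$. This shows that $\rho_n/t_n\to|A|/b$ uniformly. The second equation in \eqref{eq:main} now gives
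\[
\Div A=\kappa^2\frac{|A|}{b}\,d\tau=\kappa|A|\omega_\tau,
\]
which is impossible because this force is obstructing. The claim is proved. Since $|\sigma|_{L^2}\le|A|_{L^2}$, it implies (i).

For (ii), consider the maps $\Phi_{\tau,t\sigma}$ with $t\ge1$. By the claim and Lemma \ref{lem:lich}, their fixed points form a bounded subset of $\cC^1(M)$, and there are none for large $t$. So $\mathrm{Id}-\Phi_{\tau,\sigma}$ has degree $0$ on every sufficiently large ball. On the other hand, let $R:=\|\rho_0\|_{\cC^1}+1$. If $\delta$ is below the threshold of Lemma \ref{lem:contr}, the degree on the ball of radius $R$ equals $1$. Hence there is one fixed point inside this ball and another one outside it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vac}]
In vacuum, for $t>0$, the pair $(u,W)$ is a solution for $(\tau,\sigma)$ if and only if $(t^{-(N-2)/2}u,t^{1-N}W)$ is a solution for $(t\tau,t^{1-N}\sigma)$. This scaling preserves $[\tau]_\alpha/\min\tau$.

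If $\alpha>1/3$, we rescale so that $\min\tau=1$. Then $\|\tau-1\|_{\cC^\alpha}\le C\delta$, and Theorem \ref{th:main} applies because $\delta_0$ does not depend on the TT-tensor.

If $\alpha\le1/3$, we apply Theorem \ref{th:non} with $\tau_0=1$ and $\Sigma=\R\sigma$. It gives $\tau>0$, with $[\tau]_\alpha/\min\tau$ as small as we wish, such that there is no solution for $(\tau,t^{N-1}\sigma)$ when $t$ is large. Then there is no solution for $(t\tau,\sigma)$.
\end{proof}

\end{document}
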